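\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[theorem]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[A Converse to Honda's Theorem]{A Converse to Honda's Theorem\\ on Formal Groups and Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G10; Secondary 11F30, 14L05.}

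\begin{abstract}
Consider a formal curve on an abelian variety over~$\Q$, given by power
series with integer coefficients. It is proved that if the regular
differentials, expanded along the curve, have $n$th coefficient $o(n)$,
then these expansions are cusp forms of weight~$2$ and the curve is a
modular parametrization. No symmetry, functional equation or Euler product
is assumed. The hypothesis cannot be relaxed to~$O(n)$ on any nonzero
abelian variety. In particular, Honda's description of the formal group of
an elliptic curve by a series with small coefficients extends to a simple
abelian variety only if that variety is of $\mathrm{GL}_2$-type. The proof
plays the Atkin--Swinnerton-Dyer congruences at one prime against those at
the other primes.
\end{abstract}

\maketitle

\section{Introduction}

A well chosen parameter can make the coefficients of a differential
collapse. On the elliptic curve $y^2+y=x^3-x^2$, the invariant differential
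has exponentially growing coefficients in the usual parameter $t=-x/y$. Yet
there is a substitution $t=q-q^2-q^4+3q^5-2q^6+\cdots$, with integer
coefficients, for which
\begin{equation}\label{eq:eleven}
\frac{dt}{\sqrt{(1+t^2)^2-4t^3}}
=\prod_{n\ge1}(1-q^n)^2(1-q^{11n})^2\,dq,
\end{equation}
and on the right the $n$th coefficient is $O(n^{1/2+\epsilon})$.
Honda~\cite{Honda68,Honda70} proved that such a substitution exists for
every elliptic curve over~$\Q$, the new coefficients being those of the
$L$-series; see also~\cite{Cartier,Hill}. His theorem has been extended to
modular Jacobians~\cite{Honda70} and, by Deninger and Nart~\cite{DN}, to
abelian varieties with real multiplication. Behind it lie the congruences
of Atkin and Swinnerton-Dyer~\cite{ASD,LLsurvey}, a form of which holds on
every abelian variety. So there are two natural questions. Can the
coefficients be made small on an arbitrary abelian variety? And when they
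are small, must a modular form be responsible?

We answer both. Let $A$ be an abelian variety over~$\Q$, and let $\varphi$
be a point of~$A$ with homogeneous coordinates in~$\Z[[q]]$. For each
regular differential~$\omega$ write
$\varphi^*\omega=\sum_{n\ge1}b_n(\omega)\,q^n\,dq/q$. The main result,
Theorem~\ref{thm:main}, is that
\[
b_n(\omega)=o(n)\ \text{ for all }\omega
\quad\Longleftrightarrow\quad
\varphi\text{ is the $q$-expansion of a morphism }X_1(M)\to A
\]
for some~$M$. This is a converse theorem in which congruences do the work
that functional equations do for Hecke and Weil. It also singles out the
modular parameter $q=e^{2\pi i\tau}$ among integral parameters without
reference to the upper half-plane.

We know of no earlier converse of this kind, but two lines of work come
close. The Chudnovskys~\cite{CC} obtained isogenies of elliptic curves from
Honda's isomorphisms, and Bost~\cite{Bost} developed their idea into a
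general algebraicity criterion, on which we rely. Li and Long~\cite{LL}
combined congruences with a coefficient bound to force equalities, and so
proved the unbounded denominators conjecture for one-dimensional spaces of
cusp forms over~$\Q$. We use the same device. That conjecture was proved in
full by Calegari, Dimitrov and Tang~\cite{CDT}. In both papers the series
is known from the outset to be modular for a subgroup of finite index
in~$\mathrm{SL}_2(\Z)$, whereas here no group is given. Our main step is to
show that smallness forces~$A$ to have many endomorphisms. The modularity
theorem of Khare and Wintenberger~\cite{KW} then applies.

The following proposition shows that the hypothesis is optimal. Its proof
is only a matter of rounding.

\begin{proposition}\label{prop:round}
On every nonzero abelian variety over~$\Q$ there are uncountably many
points~$\varphi$ with homogeneous coordinates in~$\Z[[q]]$ such that
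$b_n(\omega)=O(n)$ for all~$\omega$.
\end{proposition}
\begin{remark}
There are only countably many modular parametrizations over~$\Q$, so almost
none of these points is one.
\end{remark}
\begin{proof}[Proof of Proposition~\ref{prop:round}]
Let $\lambda(t)=t+\cdots$ be the logarithm of the formal group of the
N\'eron model, with $t$ a vector of $g=\dim A$ coordinates. By
Lemma~\ref{lem:neron}, any series $t(q)=\sum_{n\ge1}t_nq^n$ with
$t_n\in\Z^g$ defines a point of the required kind. The coefficient of~$q^n$
in $\lambda(t(q))$ is $t_n$ plus a function of $t_1,\dots,t_{n-1}$. So at
each step at least two choices of~$t_n$ put it in $[-1,1]^g$. Its entries
are the numbers $b_n(\omega)/n$, for $\omega$ in a basis.
\end{proof}

Section~\ref{sec:curves} fixes the notation, and
Section~\ref{sec:congruences} derives the congruences. Their consequences
for small coefficients are worked out in Section~\ref{sec:small}. The two
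main theorems are proved in Section~\ref{sec:main} and illustrated in
genera $1$ and~$2$ in Section~\ref{sec:examples}. Some remaining questions
are listed in Section~\ref{sec:further}. The facts about modular forms that
we quote are stated in an appendix.

\section{Curves and Logarithms}\label{sec:curves}

Abelian varieties, their subvarieties and their homomorphisms are defined
over~$\Q$, and `simple' means simple over~$\Q$. `Almost all' primes means
all but finitely many. Let $A$ have dimension~$g$, Lie algebra~$\fa$, and
N\'eron model~$\cA$ over~$\Z$. Then $L:=\Lie\cA$ is a lattice in~$\fa$,
stable under~$\End(A)$. Put $L_p:=L\otimes\Z_p$. The fibre of~$\cA$
over~$\F_p$ is~$\cA_p$, and its identity component is~$\cA_p^0$.

The completion of~$\cA$ along the zero section is a formal group over~$\Z$
in coordinates $t=(t^{(1)},\dots,t^{(g)})$. Its logarithm
$\lambda(t)=\sum_I\lambda_It^I\in\fa[[t]]$ has partial derivatives
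in~$L[[t]]$, so that $|I|\lambda_I\in L$. Since $p^k/k\in p\Z_p$ for
$k\ge1$,
\begin{equation}\label{eq:logp}
t(q)\in pq\,\Z[[q]]^g\quad\Longrightarrow\quad\lambda(t(q))\in pL_p[[q]].
\end{equation}

\begin{definition}
Let $\K\subset\Q((q))$ be the field of fractions of~$\Z[[q]]$. An
\emph{integral curve} on~$A$ is a point $\varphi\in A(\K)$. By properness
it has a value $\varphi(0)\in A(\Q)$, and it is \emph{normalized} if
$\varphi(0)=0$. Its \emph{coefficients} $b_n\in\fa$ are defined by
\[
\varphi^*\omega=\sum_{n\ge1}\langle\omega,b_n\rangle\,q^n\,\frac{dq}q,
\qquad\omega\in\fa^*=H^0(A,\Omega^1).
\]
\end{definition}

Translation by $-\varphi(0)$ normalizes a curve and does not change its
coefficients. For a normalized curve,
$\log\varphi=\sum_{n\ge1}b_nq^n/n$. Statements about size refer to any norm
on $\fa\otimes\mathbb R$.

\begin{lemma}\label{lem:neron}
One has $A(\K)=\cA(\Z[[q]])$. Normalized integral curves correspond
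bijectively to vectors $t(q)\in q\Z[[q]]^g$, with
$\log\varphi=\lambda(t(q))$. In particular $b_n\in L$.
\end{lemma}
\begin{proof}
The ring $\Z[[q]]$ is a regular domain whose maximal ideals are the
$(p,q)$. Hence $\Z[[q]]\otimes\Q$ is a Dedekind domain, and
$A(\K)=A(\Z[[q]]\otimes\Q)$ by properness. The map $\Z\to\Z[[q]]$ is flat
with geometrically regular fibres. By Popescu's theorem~\cite{Popescu},
$\Z[[q]]$ is therefore a filtered colimit of smooth $\Z$-algebras~$R$. For
each of them $A(R\otimes\Q)=\cA(R)$ by the N\'eron mapping property, and
the first assertion follows in the limit.

So a normalized curve determines a vector~$t(q)$. For the converse, embed
$\cA$ in a projective space over~$\Z$ \cite[\S6.4]{BLR}, with the zero
section at $(1:0:\dots:0)$. A vector $t(q)$ gives a $\Z[[q]]$-point of the
closure of~$\cA$. This point lies in the open subscheme~$\cA$, because
every maximal ideal of $\Z[[q]]$ contains~$q$.
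\end{proof}

\section{Congruences for the Coefficients}\label{sec:congruences}

If $\ell$ is a prime of good reduction, let $C_\ell$ be the $\ell$th power
map on invariant vector fields of~$\cA_\ell$. It is a linear endomorphism
of $L/\ell L$, and it commutes with~$\End(A)$. For any prime~$p$, let $\pi$
be the Frobenius endomorphism of~$\cA_p^0$, and let $V_p$ be the
substitution $q\mapsto q^p$. The next lemma is a form of the congruences of
Atkin and Swinnerton-Dyer, Cartier and Honda.

\begin{lemma}\label{lem:ASD}
Let $\varphi$ be a normalized integral curve.
\begin{enumerate}
\item[(i)] If $\ell$ is a prime of good reduction, then
$b_{\ell n}\equiv C_\ell b_n\pmod{\ell L}$ for all~$n$.
\item[(ii)] If $p$ is any prime and $u_i\in\End(A)$ satisfy
$\sum_iu_i\pi^i=0$ on~$\cA_p^0$, then
$\sum_iu_iV_p^i\log\varphi\in pL_p[[q]]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) On invariant differentials of~$\cA_\ell$, the Cartier operator is the
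transpose of~$C_\ell$ \cite[\S7.1]{Katz72}. It commutes with pullback, and
over~$\F_\ell$ it sends $\sum x_nq^n\,dq/q$ to $\sum x_{\ell n}q^n\,dq/q$.

(ii) The series in question is the logarithm of the curve
$\psi=\sum_iu_i\circ\varphi(q^{p^i})$. Modulo~$p$ one has
$\varphi(q^p)=\pi\circ\varphi$, so $\psi$ reduces to zero. Now
apply~\eqref{eq:logp}.
\end{proof}

Let $p$ be an odd prime of good reduction, and let $P\in\Z[X]$ be the
characteristic polynomial of~$\pi$. It is monic of degree~$2g$, with
$P(0)=p^g$ and all complex roots of absolute value~$\sqrt p$. Let $P_0$ be
the product of its distinct monic irreducible factors. As $\pi$ is central
in the semisimple algebra $\End(\cA_p)\otimes\Q$, one has $P_0(\pi)=0$. For
$m$ prime to~$p$ define
\begin{equation}\label{eq:Bw}
B_m(X):=\sum_{r\ge0}\frac{b_{p^rm}}{p^r}\,X^r,\qquad
w_m(X):=P_0(X)\,B_m(X).
\end{equation}
The coefficient of~$X^r$ in~$w_m$ lies in~$L[1/p]$, and it is $m$~times the
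coefficient of~$q^{p^rm}$ in $P_0(V_p)\log\varphi$. So
Lemma~\ref{lem:ASD} gives, for every good prime $\ell\ne p$,
\begin{equation}\label{eq:w}
w_m\in pL[[X]],\qquad w_{\ell m}\equiv C_\ell\,w_m\pmod{\ell L[[X]]}.
\end{equation}

There are infinitely many series~$w_m$, but their values at a root of~$P$
are confined to a small space.

\begin{lemma}\label{lem:rank}
Let $\alpha\in\overline\Q_p$ be a root of~$P$ of multiplicity~$\mu$, with
$|\alpha|_p<1$. As $\varphi$ runs over all normalized integral curves and
$m$ over all positive integers prime to~$p$, the vectors $w_m(\alpha)$ span
a subspace of $\fa\otimes\overline\Q_p$ of dimension at most~$\mu$.
\end{lemma}
\begin{proof}
Let $H$ be the first de~Rham cohomology of~$\cA$ over~$\Z_p$, identified
with the crystalline cohomology of~$\cA_p$. The operator $F=\pi^*$ on~$H$
has characteristic polynomial~$P$ \cite{KM}, and $P_0(F)=0$. Restricting a
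class $\eta\in H$ to the formal group and integrating gives a series
$h_\eta\in\Q_p[[t]]$ with integral differential and no constant term,
well defined modulo~$\Z_p[[t]]$. For an invariant differential,
$h_\omega=\langle\omega,\lambda\rangle$. This construction commutes with
Frobenius, in the sense that $h_{F\eta}(t)\equiv h_\eta(t^p)$, with the
$p$th power taken in each coordinate \cite[\S5]{Katz81}.

Substitute $t=t(q)$. One has $t(q)^p\equiv t(q^p)\pmod p$, all derivatives
of~$h_\eta$ of positive order are integral, and $p^{|I|}/I!\in\Z_p$. So
Taylor's formula gives
\[
h_{F\eta}(t(q))\equiv V_p\,h_\eta(t(q))\pmod{\Z_p[[q]]}.
\]
Let $\rho(\eta)$ be the series in~$X$ whose $r$th coefficient is $m$~times
the coefficient of~$q^{p^rm}$ in $h_\eta(t(q))$. Then
$\rho\colon H\to\Q_p[[X]]/\Z_p[[X]]$ is linear, and
\[
\rho(F\eta)=X\rho(\eta),\qquad\rho(\omega)=\langle\omega,B_m\rangle.
\]
Since $P_0(F)=0$, multiplying a representative of $\rho(\eta)$ by~$P_0$
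gives an element of~$\Z_p[[X]]$, well defined modulo~$P_0$. Let
$\xi(\eta)$ be its value at~$\alpha$. The linear form
$\xi\colon H\to\overline\Q_p$ satisfies $\xi\circ F=\alpha\xi$, and such
forms make up a space of dimension at most~$\mu$. Finally,
$\xi(\omega)=\langle\omega,w_m(\alpha)\rangle$ for invariant~$\omega$.
\end{proof}

\section{Consequences of Smallness}\label{sec:small}

\subsection{Bost's criterion}

The following is the case of abelian varieties over~$\Q$ in
\cite[Thm.~2.3]{Bost}. Part~(ii) is part~(i) applied to the graph of~$u$.

\begin{theorem}[Bost]\label{thm:bost}
{\rm(i)} Let $\mathfrak b\subset\fa$ be a subspace such that the reduction
of $\mathfrak b\cap L$ is stable under~$C_\ell$ for almost all~$\ell$. Then
$\mathfrak b$ is the Lie algebra of an abelian subvariety.

{\rm(ii)} A linear map $u\colon\Lie A\to\Lie A'$ whose reduction commutes
with the maps~$C_\ell$ for almost all~$\ell$ comes from
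$\Hom(A,A')\otimes\Q$.
\end{theorem}

\subsection{Powers of one prime}

Suppose that $b_{p^rm}=o(p^r)$ as $r\to\infty$. The coefficients of~$w_m$
then tend to zero, and by~\eqref{eq:w} they lie in a lattice. Hence
\emph{$w_m$ is a polynomial}. The $p$-adic vectors of Lemma~\ref{lem:rank}
thus become algebraic, and they can be reduced modulo the other primes.
This is what brings Theorem~\ref{thm:bost} into play.

\begin{proposition}\label{prop:key}
Let $A$ be simple, and let $E$ be the centre of $D:=\End(A)\otimes\Q$, with
ring of integers~$\mathcal O_E$. Let $p$ be an odd prime of good reduction,
and $\varphi$ a normalized integral curve for which every~$w_m$ is a
polynomial. Then $P_0$ has a monic divisor $Q\in\mathcal O_E[X]$ such that
\[
\deg Q\le2,\qquad QB_m\in\fa[X]\quad\text{for all $m$ prime to~$p$.}
\]
If $\dim_E\fa>1$ and $P$ has no repeated root, one may take $Q=1$.
\end{proposition}
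\begin{proof}
Put $\Lambda:=L[X]/P_0L[X]$, a lattice in $\fa[X]/P_0\fa[X]$. Let
$\cM_0\subset\Lambda$ be the subgroup generated by the classes of
$uX^iw_m$, with $u\in\End(A)$, $i\ge0$ and $p\nmid m$. Let $\cM$ be its
$\Q$-span, and $\cM_1:=\cM\cap\Lambda$. Consider the algebra
\[
\cS:=\{\,u\in\End_\Q(\fa): u\cM\subset\cM\,\},
\]
where $u$ acts on coefficients. It contains~$D$.

We first show that $\cS\supset\End_E(\fa)$. By~\eqref{eq:w}, the image
of~$\cM_0$ in $\Lambda/\ell\Lambda$ is stable under~$C_\ell$ for good
$\ell\ne p$. As $\cM_0$ has finite index in~$\cM_1$, this image is
$\cM_1/\ell\cM_1$ for almost all~$\ell$. Now $\cS\cap\End(L)$ is the kernel
of the homomorphism
\[
\End(L)\longrightarrow\Hom(\cM_1,\Lambda/\cM_1)
\]
of free $\Z$-modules of finite rank, and formation of this kernel commutes
with reduction modulo almost all~$\ell$. So for almost all~$\ell$, the
map~$C_\ell$ is the reduction of an element of $\cS\cap\End(L)$.

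Since $A$ is simple, Theorem~\ref{thm:bost}(i) shows that $\fa$ is a simple
$\cS$-module. By Theorem~\ref{thm:bost}(ii), its commutant~$E'$ is
contained in~$D$. It also commutes with $D\subset\cS$, so $E'\subset E$.
The Jacobson density theorem gives
$\cS=\End_{E'}(\fa)\supset\End_E(\fa)$, as claimed.

Thus $\cM$ is a subspace of $\fa\otimes_E\bigl(E[X]/(P_0)\bigr)$ stable
under $\End_E(\fa)$ and under~$X$. It must equal $\fa\otimes_EI$ for an
ideal~$I$ of $E[X]/(P_0)$. Write $I=(R)$ and $P_0=QR$, with $Q,R$ monic.
They lie in $\mathcal O_E[X]$, because their roots are algebraic integers.
Each $w_m=RQB_m$ belongs to $R\,\fa[X]$, whence $QB_m\in\fa[X]$. Moreover
\begin{equation}\label{eq:dimM}
\dim_\Q\cM=g\deg Q.
\end{equation}

It remains to bound this dimension. The roots of~$P_0$ are simple, so
$\cM\otimes\overline\Q=\bigoplus_\alpha W_\alpha$, where $\alpha$ runs over
these roots and $W_\alpha\subset\fa\otimes\overline\Q$ is spanned by the
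vectors $u\,w_m(\alpha)$, $u\in\End(A)$. Both $\dim W_\alpha$ and the
multiplicity~$\mu_\alpha$ of~$\alpha$ in~$P$ depend only on the Galois
orbit of~$\alpha$. Fix an embedding $\overline\Q\subset\overline\Q_p$. The
norm of~$\alpha$ is, up to sign, a positive power of~$p$, so each orbit
contains a root with $|\alpha|_p<1$. Since $uw_m$ is the
series~\eqref{eq:Bw} of the curve $u\circ\varphi$, Lemma~\ref{lem:rank}
gives $\dim W_\alpha\le\mu_\alpha$ for that root, and hence for all roots.
Therefore $\dim\cM\le2g$, and $\deg Q\le2$ by~\eqref{eq:dimM}.

Finally, $W_\alpha$ is stable under $\End_E(\fa)$, so its dimension is a
multiple of $\dim_E\fa$. If $\dim_E\fa>1$ and all $\mu_\alpha=1$, then
$\cM=0$ and $Q=1$.
\end{proof}

\subsection{Euler products}

Smallness at all indices will be used through the following lemma.

\begin{lemma}\label{lem:euler}
Let $\fa$ be a finite-dimensional vector space over a number field~$E$. For
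each prime~$p$ let $T_p=1+x_pX+y_pX^2\in E[X]$, where $x_p,y_p\to0$ in
every complex embedding of~$E$. Let $\beta=\sum_{n\ge1}\beta_nq^n$, with
$\beta_n\in\fa$ and $\beta_n\to0$. If the coefficients~$c_n$ of
$c:=\prod_pT_p(V_p)\,\beta$ lie in a lattice, then $c$ is a polynomial.
\end{lemma}
\begin{proof}
Let $\delta$ be the least norm of a nonzero vector of the lattice. The
$n$th coefficient of $T_p(V_p)\beta$ is
$\beta_n+x_p\beta_{n/p}+y_p\beta_{n/p^2}$, where terms with non-integral
index are zero. As $(\beta_n)$ tends to zero, there is $p_0$ such that this
coefficient has norm less than~$\delta$ whenever $p>p_0$ and $p\mid n$.

Suppose that $p>p_0$ and that $c_n\ne0$ for some multiple~$n$ of~$p$. Take
the least such~$n$. Since
$T_p(V_p)\beta=\prod_{\ell\ne p}T_\ell(V_\ell)^{-1}c$, its $n$th
coefficient is $c_n$ plus an $E$-linear combination of the $c_{n/d}$ with
$d>1$ and $p\nmid d$. These vanish by minimality, so $\|c_n\|<\delta$, a
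contradiction.

Hence $c_n=0$ unless all prime factors of~$n$ are at most~$p_0$. For
such~$n$, $c_n$~is the $n$th coefficient of
$\prod_{p\le p_0}T_p(V_p)\,\beta$. This product is finite, so its
coefficients tend to zero, and $c_n=0$ for large~$n$.
\end{proof}

\section{Main Results}\label{sec:main}

A simple abelian variety is of \emph{$\mathrm{GL}_2$-type} if
$\End(A)\otimes\Q$ is a number field of degree $\dim A$. The first theorem
obtains this property from a hypothesis much weaker than $b_n=o(n)$. Its
proof makes no use of modular forms.

\begin{theorem}\label{thm:GL2}
Let $A$ be simple, and let $\varphi$ be a nonconstant integral curve
on~$A$. Suppose that for almost all primes~$p$ and every~$m$ prime to~$p$,
one has $b_{p^rm}=o(p^r)$ as $r\to\infty$. Then $A$ is of
$\mathrm{GL}_2$-type.
\end{theorem}
\begin{remark}
No uniformity in $p$ or~$m$ is required. Conversely, by (A1) and~(A2) of
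the appendix, a simple variety of $\mathrm{GL}_2$-type carries a
nonconstant integral curve with $b_n=O(n^{1/2+\epsilon})$.
\end{remark}
\begin{proof}[Proof of Theorem~\ref{thm:GL2}]
Normalize~$\varphi$, and let $\mathfrak b\ne0$ be the span of the~$b_n$.
They generate a subgroup of finite index in $\mathfrak b\cap L$, so
Lemma~\ref{lem:ASD}(i) and Theorem~\ref{thm:bost}(i) give
$\mathfrak b=\fa$. Choose $m_1,\dots,m_g$ such that the $b_{m_i}$ form a
basis of~$\fa$. Let $D$ and~$E$ be as in Proposition~\ref{prop:key}.

Take $p$ large enough that it is odd and of good reduction, that the
hypothesis holds at~$p$, that $p\nmid m_1\cdots m_g$, that the $b_{m_i}$
form a basis of~$L_p$, and that $\mathcal O_E$ preserves~$L_p$. All the
$w_m$ are then polynomials. Let $Q$ be given by
Proposition~\ref{prop:key}, and put $R=P_0/Q$. The polynomial $QB_m$ is the
quotient of $w_m\in pL[X]$ by the monic polynomial $R\in\mathcal O_E[X]$.
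Long division shows that
\begin{equation}\label{eq:QB}
QB_m\in pL_p[X].
\end{equation}

The constant term of~\eqref{eq:QB} reads $Q(0)b_m\in pL_p$. Taking
$m=m_1,\dots,m_g$, we see that $s:=Q(0)/p$ preserves~$L_p$. So $s$ is
integral at~$p$, and is a nonzero algebraic integer. All its conjugates
have absolute value $p^{(\deg Q)/2-1}$. As $\deg Q\le2$, it follows that
$\deg Q=2$ and that $s$ is a unit.

Write $Q=X^2-aX+sp$. The coefficient of~$X$ in~\eqref{eq:QB} reads
$s\,b_{pm}\equiv a\,b_m\pmod{pL_p}$. By Lemma~\ref{lem:ASD}(i), $C_p$~and
multiplication by $a/s\in\mathcal O_E$ agree on the basis $(b_{m_i})$ of
$L/pL$. So they are equal.

This holds for almost all~$p$. Every $E$-line in~$\fa$ therefore satisfies
the hypothesis of Theorem~\ref{thm:bost}(i), and is all of~$\fa$. Thus
$[E:\Q]=g$. Since $D$ acts faithfully and $E$-linearly on~$\fa$, also
$D=E$.
\end{proof}

Below, $X_1(M)$ denotes the model over~$\Q$ whose function field consists
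of the modular functions for~$\Gamma_1(M)$ with $q$-expansion
in~$\Q((q))$.

\begin{theorem}\label{thm:main}
Let $\varphi$ be an integral curve on an abelian variety~$A$ over~$\Q$. The
following are equivalent.
\begin{enumerate}
\item[(i)] $b_n=o(n)$.
\item[(ii)] For some~$M$ and every $\omega\in\fa^*$, the series
$\sum_n\langle\omega,b_n\rangle q^n$ is a cusp form of weight~$2$
for~$\Gamma_1(M)$.
\item[(iii)] For some~$M$, the curve~$\varphi$ is the $q$-expansion of a
morphism $X_1(M)\to A$.
\end{enumerate}
\end{theorem}
\begin{remark}
There is consequently a gap in the possible rates of growth: either
$b_n=O(n^{1/2+\epsilon})$ for every $\epsilon>0$, or
$\limsup\|b_n\|/n>0$.
\end{remark}
\begin{remark}
The theorem covers abelian varieties over a number field~$F$ as well, since
a point over $F\otimes\K$ is an integral curve on the Weil restriction. If
$b_n=o(n)$ at every archimedean place, its affine coordinates are modular
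functions for some~$\Gamma_1(M)$.
\end{remark}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Normalize~$\varphi$. That (iii) implies~(i) follows from~(A2).

Assume~(i). To prove~(ii), compose~$\varphi$ with an isogeny from~$A$ to a
product of simple varieties and treat each factor separately. So let $A$ be
simple and $\varphi$ nonconstant. By Theorem~\ref{thm:GL2},
$E=\End(A)\otimes\Q$ is a field of degree~$g$. Let $f=\sum a_nq^n$
and~$\varepsilon$ be as in~(A1), and put
\[
T_p(X):=1-\frac{a_p}p\,X+\frac{\varepsilon(p)}p\,X^2,
\qquad\text{so that}\qquad
\frac1{T_p(X)}=\sum_{r\ge0}\frac{a_{p^r}}{p^r}\,X^r.
\]

Fix $k\ge1$ with $k\mathcal O_E\subset\End(A)$. By~(A1), the endomorphism
$kp\,T_p(\pi)$ of~$\cA_p^0$ vanishes on the $\ell$-adic Tate module, for
$\ell\ne p$. Its image therefore has no abelian or toric part. It is
unipotent, hence killed by a power of~$p$, and it is zero if the reduction
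is good. By Lemma~\ref{lem:ASD}(ii) there are integers $k_p\ge1$, equal
to~$k$ for almost all~$p$, such that
\begin{equation}\label{eq:Tp}
T_p(V_p)\log\varphi\in k_p^{-1}L_p[[q]].
\end{equation}

Put $\sum c_nq^n:=\prod_pT_p(V_p)\log\varphi$. The polynomials~$T_\ell$
with $\ell\ne p$ have $p$-integral coefficients, so \eqref{eq:Tp} gives
$c_n\in k_p^{-1}\mathcal O_EL_p$ for every~$p$. This module is~$L_p$ for
almost all~$p$. Hence the~$c_n$ lie in a lattice of~$\fa$, and by
Lemma~\ref{lem:euler} only finitely many are nonzero. Inverting the Euler
product and applying $q\,d/dq$ yields the finite sum
\begin{equation}\label{eq:old}
\sum_{n\ge1}b_nq^n=\sum_m m\,f(q^m)\,c_m.
\end{equation}
Every $\Q$-linear form on~$E$ is a complex linear combination of the
embeddings $\sigma\colon E\to\mathbb C$. So pairing~\eqref{eq:old}
with~$\omega$ gives a finite linear combination of the cusp forms
$f^\sigma(q^m)$. This proves~(ii).

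Now assume~(ii). Let $J$ be the Jacobian of~$X_1(M)$, and $\gamma\in J(\K)$
the $q$-expansion of the Abel--Jacobi map based at~$\infty$. By~(A2),
$\Lie J$ is dual to the space of cusp forms of weight~$2$ with rational
coefficients. The $n$th coefficient $e_n$ of~$\gamma$ is the functional
`$n$th Fourier coefficient', so the~$e_n$ span~$\Lie J$. By~(ii) there is a
linear map $u\colon\Lie J\to\fa$ with $u(e_n)=b_n$ for all~$n$.
Lemma~\ref{lem:ASD}(i), applied to $\gamma$ and to~$\varphi$, shows that
$u$ commutes with~$C_\ell$ for almost all~$\ell$. By
Theorem~\ref{thm:bost}(ii), some multiple $\nu u$ with $\nu\ge1$ is induced
by a homomorphism $h\colon J\to A$. Comparing logarithms gives
$\nu\varphi=h\circ\gamma$.

Thus $\varphi$ factors through the \'etale cover of~$X_1(M)$ obtained by
pulling back multiplication by~$\nu$ on~$A$. Any affine coordinate $y\in\K$
of~$\varphi$ is accordingly algebraic over~$\Q(j)$, and is a modular
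function for a subgroup of finite index in $\mathrm{SL}_2(\Z)$. Choose a
nonzero $G\in\Z[j]$ such that $Gy$ is integral over~$\Z[j]$. Then $Gy$ is
holomorphic on the upper half-plane. It lies in $\Z[[q]][1/q]$, because
that ring contains~$j$ and is integrally closed in~$\K$. So
$\Delta^rGy\in\Z[[q]]$ for large~$r$, where $\Delta$ is the discriminant
form. By~(A3), $y$~is invariant under a principal congruence
subgroup~$\Gamma(M')$. Being a series in~$q$, it is invariant
under~$\Gamma_1(M')$. Taking a common level for the coordinates
gives~(iii).
\end{proof}

\begin{corollary}\label{cor:variety}
Let $Y$ be a smooth, projective, geometrically connected variety over~$\Q$,
and let $x\in Y(\K)$. If the pullbacks by~$x$ of all regular $1$-forms
on~$Y$ have $n$th coefficient~$o(n)$, they are cusp forms of weight~$2$ for
some~$\Gamma_1(M)$, times $dq/q$. If moreover $Y$ is a curve of positive
genus, then $x$ is the $q$-expansion of a morphism $X_1(M')\to Y$ for
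some~$M'$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} to the image of~$x$ under the Albanese map
based at $x(0)\in Y(\Q)$. All regular $1$-forms are pulled back along this
map, and for a curve of positive genus it is a closed immersion.
\end{proof}

\section{Explicit Cases: Genera $1$ and $2$}\label{sec:examples}

\subsection{Genus $1$}

Let $A$ be an elliptic curve with $L$-series $\sum a_nn^{-s}$, and identify
$L$ with~$\Z$. The group $\cA_p^0$ is an elliptic curve, a torus or the
additive group, and in each case $p\,T_p(\pi)=0$. So \eqref{eq:Tp} holds
with $k_p=1$, and every normalized integral curve satisfies
\begin{equation}\label{eq:elliptic}
\lambda(t(q))=\sum_{m\ge1}c_m\sum_{n\ge1}\frac{a_n}n\,q^{mn},
\qquad c_m\in\Z.
\end{equation}
Here $c_m$ is $t_m$ plus a function of $t_1,\dots,t_{m-1}$, so each
sequence of integers $(c_m)$ occurs exactly once. The sequence
$(1,0,0,\dots)$ gives Honda's substitution, of which \eqref{eq:eleven} is
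an instance. By Lemma~\ref{lem:euler}, the coefficients
of~\eqref{eq:elliptic} tend to zero precisely when $(c_m)$ has finite
support.

\subsection{Genus $2$}

In higher genus a single prime can supply an obstruction.

\begin{proposition}
Let $t\in q+q^2\Z[[q]]$, and write
\[
\frac{dt}{\sqrt{1-4t+1024t^5}}=\sum_{n\ge1}u_nq^n\frac{dq}q,\qquad
\frac{t\,dt}{\sqrt{1-4t+1024t^5}}=\sum_{n\ge1}v_nq^n\frac{dq}q.
\]
Then for some~$m$ prime to~$5$,
\[
\limsup_{r\to\infty}\ 5^{-r}\bigl(|u_{5^rm}|+|v_{5^rm}|\bigr)>0.
\]
\end{proposition}
\begin{proof}
The series $x=4t$ and $y=\sqrt{1-4t+1024t^5}$ lie in~$\Z[[q]]$ and satisfy
$y^2=x^5-x+1$. They give an integral curve on the Jacobian~$A$ of this
curve, with $b_n=(4u_n,16v_n)$ in the basis dual to $dx/y$, $x\,dx/y$. The
quintic has Galois group~$S_5$, so $\End(A)=\Z$ by a theorem of
Zarhin~\cite{Zarhin}. At $p=5$ the reduction is good, with $11$~points
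over~$\F_5$ and $31$ over~$\F_{25}$. Hence
\[
P=X^4+5X^3+15X^2+25X+25,
\]
which has no repeated root. If the conclusion failed, every~$w_m$ would be
a polynomial, and Proposition~\ref{prop:key} would apply with $Q=1$.
Dividing $w_1\in5L[X]$ by~$P$ would give $B_1\in5L[X]$. But $b_1=(4,0)$ is
nonzero modulo~$5$.
\end{proof}

\section{Further Questions}\label{sec:further}

Three questions are left open here. The first is whether, on a simple
abelian variety, it is enough that one nonzero differential have
coefficients~$o(n)$. Our argument needs all of them, because the maps
$C_\ell$ in~\eqref{eq:w} mix the components of~$w_m$.

The second concerns differentials with poles. Theorem~\ref{thm:bost} holds
for all commutative algebraic groups, so one expects an analogue of
Theorem~\ref{thm:main} for generalized Jacobians. It would not detect
Eisenstein series of weight~$2$, whose coefficients are not~$o(n)$. To
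characterize modular units one needs a different notion of smallness.

The third concerns higher weight. In weight~$k$ the natural modulus of the
congruences is~$n^{k-1}$ \cite{LLsurvey}, which suggests the hypothesis
$b_n=o(n^{k-1})$. What is lacking is a substitute for
Theorem~\ref{thm:bost}.

\appendix
\section*{Appendix. Modular Forms}

The following known results were used in Sections \ref{sec:main}
and~\ref{sec:examples}.

\begin{itemize}
\item[(A1)] Let $A$ be simple and of $\mathrm{GL}_2$-type, with
$E=\End(A)\otimes\Q$. Then $A$ is a quotient of some~$J_1(N)$. There is a
newform $f=\sum a_nq^n$ of weight~$2$, level~$N$ and
character~$\varepsilon$, with coefficient field identified with~$E$, such
that for all primes $p\ne\ell$,
\[
p-a_p\pi+\varepsilon(p)\pi^2=0
\]
on the rational $\ell$-adic Tate module of~$\cA_p^0$. Here
$\varepsilon(p)=0$ if $p\mid N$, and $|a_p|\le2\sqrt p$ in every complex
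embedding.

Indeed, modularity follows from Ribet's theorem~\cite[Thm.~4.4]{Ribet} and
Serre's conjecture, proved in~\cite{KW,Kisin}. Let $W$ be the rational Tate
module of~$A$, and choose $f$ so that its Galois representation is
$W^*(1)$. (This is the complex conjugate of the newform attached to~$W$.)
By Carayol~\cite{Carayol}, the arithmetic Frobenius~$\mathrm{Fr}_p$ on the
inertia coinvariants of~$W^*(1)$ satisfies
$\det(1-Z\,\mathrm{Fr}_p)=1-a_pZ+\varepsilon(p)pZ^2$, the determinant being
taken over $E\otimes\Q_\ell$. Duality and the Cayley--Hamilton theorem give
the displayed relation on the inertia invariants of~$W$. These form the
rational Tate module of~$\cA_p^0$ \cite[\S1]{ST}.

\item[(A2)] Every function on~$X_1(M)$ defined over~$\Q$ is a quotient of
modular forms with integer coefficients, so its $q$-expansion lies in~$\K$.
The regular differentials over~$\Q$ are the $h\,dq/q$, where $h$ is a cusp
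form of weight~$2$ with rational coefficients. The $n$th coefficient of~$h$
is $O(n^{1/2+\epsilon})$. See \cite[Chs.~3, 6 and~7]{Shimura}
and~\cite[Thm.~8.2]{Deligne}.

\item[(A3)] Suppose that a series in~$\Z[[q]]$ is a modular form of
integral weight for a subgroup of finite index in~$\mathrm{SL}_2(\Z)$,
holomorphic on the upper half-plane and meromorphic at the cusps. Then it
is modular for a congruence subgroup. This is the main theorem
of~\cite{CDT}. It was used only to deduce (iii) from~(ii) in
Theorem~\ref{thm:main}.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{ASD} A.~O.~L. Atkin and H.~P.~F. Swinnerton-Dyer, \emph{Modular
forms on noncongruence subgroups}, Combinatorics, Proc. Sympos. Pure Math.,
vol.~19, Amer. Math. Soc., 1971, pp.~1--25.

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron
models}, Springer, 1990.

\bibitem{Bost} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations
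over number fields}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{93}
(2001), 161--221.

\bibitem{CDT} F.~Calegari, V.~Dimitrov and Y.~Tang, \emph{The unbounded
denominators conjecture}, J. Amer. Math. Soc. \textbf{38} (2025), 627--702.

\bibitem{Carayol} H.~Carayol, \emph{Sur les repr\'esentations
$\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci.
\'Ecole Norm. Sup. (4) \textbf{19} (1986), 409--468.

\bibitem{Cartier} P.~Cartier, \emph{Groupes formels, fonctions automorphes
et fonctions zeta des courbes elliptiques}, Actes du Congr\`es
International des Math\'ematiciens (Nice, 1970), vol.~2, pp.~291--299.

\bibitem{CC} D.~V. Chudnovsky and G.~V. Chudnovsky, \emph{Pad\'e
approximations and Diophantine geometry}, Proc. Nat. Acad. Sci. U.S.A.
\textbf{82} (1985), 2212--2216.

\bibitem{Deligne} P.~Deligne, \emph{La conjecture de Weil.~I}, Publ. Math.
Inst. Hautes \'Etudes Sci. \textbf{43} (1974), 273--307.

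\bibitem{DN} C.~Deninger and E.~Nart, \emph{Formal groups and $L$-series},
Comment. Math. Helv. \textbf{65} (1990), 318--333.

\bibitem{Hill} W.~L. Hill, \emph{Formal groups and zeta-functions of
elliptic curves}, Invent. Math. \textbf{12} (1971), 321--336.

\bibitem{Honda68} T.~Honda, \emph{Formal groups and zeta-functions}, Osaka
J. Math. \textbf{5} (1968), 199--213.

\bibitem{Honda70} T.~Honda, \emph{On the theory of commutative formal
groups}, J. Math. Soc. Japan \textbf{22} (1970), 213--246.

\bibitem{Katz72} N.~M. Katz, \emph{Algebraic solutions of differential
equations ($p$-curvature and the Hodge filtration)}, Invent. Math.
\textbf{18} (1972), 1--118.

\bibitem{Katz81} N.~M. Katz, \emph{Crystalline cohomology, Dieudonn\'e
modules, and Jacobi sums}, Automorphic forms, representation theory and
arithmetic (Bombay, 1979), Springer, 1981, pp.~165--246.

\bibitem{KM} N.~M. Katz and W.~Messing, \emph{Some consequences of the
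Riemann hypothesis for varieties over finite fields}, Invent. Math.
\textbf{23} (1974), 73--77.

\bibitem{KW} C.~Khare and J.-P. Wintenberger, \emph{Serre's modularity
conjecture. I,~II}, Invent. Math. \textbf{178} (2009), 485--504, 505--586.

\bibitem{Kisin} M.~Kisin, \emph{Modularity of $2$-adic Barsotti--Tate
representations}, Invent. Math. \textbf{178} (2009), 587--634.

\bibitem{LL} W.-C.~W. Li and L.~Long, \emph{Fourier coefficients of
noncongruence cuspforms}, Bull. Lond. Math. Soc. \textbf{44} (2012),
591--598.

\bibitem{LLsurvey} W.-C.~W. Li and L.~Long, \emph{Atkin and Swinnerton-Dyer
congruences and noncongruence modular forms}, arXiv:1303.6228.

\bibitem{Popescu} D.~Popescu, \emph{General N\'eron desingularization and
approximation}, Nagoya Math. J. \textbf{104} (1986), 85--115.

\bibitem{Ribet} K.~A. Ribet, \emph{Abelian varieties over $\mathbf Q$ and
modular forms}, Algebra and topology 1992 (Taej\u{o}n), pp.~53--79;
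arXiv:alg-geom/9208002.

\bibitem{ST} J.-P. Serre and J.~Tate, \emph{Good reduction of abelian
varieties}, Ann. of Math. (2) \textbf{88} (1968), 492--517.

\bibitem{Shimura} G.~Shimura, \emph{Introduction to the arithmetic theory
of automorphic functions}, Princeton Univ. Press, 1971.

\bibitem{Zarhin} Yu.~G. Zarhin, \emph{Hyperelliptic Jacobians without
complex multiplication}, Math. Res. Lett. \textbf{7} (2000), 123--132.

\end{thebibliography}

\end{document}
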